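\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsthm,amsfonts,amsmath,mathrsfs,dsfont}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\newtheorem{cl}[thm]{COROLLARY}
\theoremstyle{definition}
\newtheorem{defn}[thm]{DEFINITION}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\one}{{\mathds 1}}
\newcommand{\e}{\varepsilon}
\newcommand{\scA}{{\mathscr A}}
\newcommand{\scK}{{\mathscr K}}
\newcommand{\Ent}{{\mathsf S}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cF}{{\mathcal F}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\fl}{fl}

\title[Uncomputability for Fermionic Gaussian operations]{Uncomputability of entropy and capacity for Gaussian quantum operations on finite Fermion systems}
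\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Psi$ be a Gaussian quantum operation on the CAR algebra of a finite Fermion system, given by the pair of matrices that describes its action on covariances. We prove that no algorithm can determine the regularized minimum output entropy of $\Psi$ to within an error of $1$, even when $\Psi$ is gauge invariant. The same is true of the classical capacity of a Fermionic Mehler operation under a quadratic energy constraint. For Bosons, by contrast, this capacity is given by a finite dimensional variational formula. It also follows that gauge invariant Gaussian operations violate the additivity of the minimum output entropy by arbitrarily large amounts.

These results rest on a Gaussian optimizer theorem. For every Fermionic Gaussian operation followed by strong noise, Gaussian inputs minimize the regularized output entropy to leading order, with an error per mode that does not depend on the number of modes. Its proof uses a monotonicity formula for the Fisher information and a matrix Li--Yau inequality. The Gaussian variational problem that remains is shown to encode the halting problem, by way of ${\rm MIP}^*={\rm RE}$.
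\end{abstract}

\maketitle

\centerline{Keywords: Fermions, Gaussian operations, minimum output entropy, capacity}
\centerline{Subject Classification Numbers: 81P47, 46L57, 81V74, 03D35}

\section{Introduction}

The Gaussian operations of a finite Fermion system are among the most explicit quantum operations there are. The gauge invariant ones were constructed by Hugenholtz and Kadison \cite{HK75} and by Evans \cite{E79}. Carlen \cite{C26} recently proved that, on the gauge invariant part of the CAR algebra and up to the particle-hole automorphism, they are the only one-to-one quantum operations that preserve the gauge invariant Gaussian states. He also classified their semigroups. The present paper is about the entropy that these operations produce and the information that they can carry.

Let $Z_1,\dots,Z_n$ satisfy the canonical anti-commutation relations and act irreducibly on $\scK$. Let $\scA$ be the algebra they generate and $\tau$ its normalized trace. Put $N=2n$, and define the Majorana operators $c_1,\dots,c_N$ by $Z_j=\frac12(c_{2j-1}+ic_{2j})$. The ordered products $c_A$, $A\subseteq\{1,\dots,N\}$, form an orthonormal basis of $\scA$ for the inner product $\tau(T^*T')$. An operator is {\em even} or {\em odd} if it is a combination of the $c_A$ with $|A|$ even or odd respectively.

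Density matrices are taken with respect to $\tau$. Unless we say otherwise they are even, as parity superselection requires. The von Neumann entropy is
$$
\Ent(\rho)=n\log 2-D(\rho)\ ,\qquad D(\rho):=\tau(\rho\log\rho)\ .
$$
The {\em covariance} of $\rho$ is the matrix $(\Gamma_\rho)_{jk}=\frac12\tau(\rho[c_j,c_k])$. It is a purely imaginary Hermitian contraction, and every such matrix is the covariance of a Gaussian state. After an orthogonal change of the $c_j$, the eigenvalues $\pm\gamma_j$ of $\Gamma_\rho$ are the expectations of the commuting unitaries $\pm ic_{2j-1}c_{2j}$. Measuring these, and using subadditivity and Pinsker's inequality, one finds
\begin{equation}\label{PINSKER}
D(\rho)\geq \tfrac14\Tr\Gamma_\rho^2\ .
\end{equation}

Following Gross \cite{Gr75}, we split left multiplication by $c_j$ into two parts. Define $\partial_jc_A=c_jc_A$ if $j\in A$ and $\partial_jc_A=0$ otherwise, and define $\theta_jT=c_jT-\partial_jT$.

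\begin{defn}
An {\em admissible pair} $(X,Y)$ consists of a real $N\times N$ matrix $X$ and a purely imaginary Hermitian $N\times N$ matrix $Y$ with $\pm Y\leq \one-XX^T$. The corresponding {\em Gaussian operation} is the linear map $\Psi=\Psi_{X,Y}$ on $\scA$ determined by
\begin{equation}\label{PSIDEF}
\Psi(\one)=\exp\Big(-\tfrac12\sum_{j,k}Y_{jk}\theta_j\theta_k\Big)\one
\qquad{\rm and}\qquad \Psi\theta_j=\sum_kX_{kj}\theta_k\Psi\ .
\end{equation}
\end{defn}

This map is completely positive and trace preserving \cite{B05a}. Its adjoint replaces $c$ by $Xc+(\one-XX^T)^{1/2}c'$ and takes the expectation in a Gaussian state of the auxiliary Majorana operators $c'$. It acts on covariances by $\Gamma\mapsto X\Gamma X^T+Y$.

Write $\C^N=\C^n\otimes\C^2$ and $s=\left[\begin{smallmatrix}0&-i\\ i&0\end{smallmatrix}\right]$. We call a matrix {\em gauge invariant} if it commutes with $\one\otimes s$. If $X$ and $Y$ are gauge invariant, then $\Psi_{X,Y}$ is the Evans-Hugenholtz-Kadison operation of \cite{C26} with symbol map $Q\mapsto SQS^*+R$. Here $S$ and $\one-SS^*-2R$ are the restrictions of $X$ and $Y$ to the $-1$-eigenspace of $\one\otimes s$. If moreover $0<X\leq\one$ and $Y=0$, then $\Psi_{X,0}$ belongs to a Fermionic Mehler semigroup with tracial steady state, and we call it a {\em Mehler operation}. The simplest of these is
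$$
P_\e c_A=\e^{|A|/2}c_A\ ,\qquad 0<\e\leq 1\ ,
$$
and $P_\e\Psi_{X,Y}=\Psi_{\sqrt\e X,\e Y}$.

Using $\Psi=\Psi_{X,Y}$ on $k$ copies of the system gives the graded tensor power $\Psi^{(k)}:=\Psi_{X\otimes\one_k,Y\otimes\one_k}$. We usually write $X$ for $X\otimes\one_k$, and likewise for other matrices.

\begin{defn}
Let $\Ent_{\min}(\Psi)=\min_\rho\Ent(\Psi\rho)$. The {\em regularized minimum output entropy} is $\Ent_\infty(\Psi)=\lim_{k}\frac1k\Ent_{\min}(\Psi^{(k)})$. Let $\Ent^{G}_\infty(\Psi)$ be the same quantity with the minimum restricted to Gaussian inputs.

Let $H$ be purely imaginary and Hermitian, so that $\Tr(H\Gamma_\rho)$ is the expectation of a quadratic Hamiltonian. Let $E\geq\min_\rho\Tr(H\Gamma_\rho)$. The {\em energy constrained classical capacity} is
$$
C(\Psi,H,E)=\lim_{k\to\infty}\frac1k\sup\Big\{\Ent(\Psi^{(k)}\bar\rho)-\sum_xp_x\Ent(\Psi^{(k)}\rho_x)\Big\}\ ,
$$
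where the supremum is over ensembles whose average $\bar\rho=\sum_xp_x\rho_x$ satisfies $\Tr(H\Gamma_{\bar\rho})\leq kE$.
\end{defn}

By the Holevo-Schumacher-Westmoreland theorem with an input constraint \cite{Ho12}, $C$ is the largest rate of reliable classical communication at mean energy $E$ per use. Two questions are basic:

\smallskip
\noindent$\bullet$ Is the output entropy of a Gaussian operation minimized by Gaussian inputs?

\smallskip
\noindent$\bullet$ Can $\Ent_\infty$ and $C$ be expressed by formulas in the matrices that define them?

\smallskip
Bravyi \cite{B05b} took up these questions in 2005 for $Y=0$ and without an energy constraint. He found the optimal Gaussian input for one use and conjectured that no other input is better. Salek, Negari, Smith, Eisert and Leung \cite{SNSEL26} recently showed that $\Ent_{\min}$ is not additive for graded tensor products. In their example an unpaired Majorana operator costs $\frac12\log2$, and $\Ent_\infty$ still has a closed form.

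Our first theorem answers the first question to leading order in the presence of strong noise. For real $X$ and Hermitian $Y$, define
\begin{equation}\label{VDEF}
V(X,Y):=\sup_{r\geq1}\ \max\Big\{\frac1r\Tr\big(X\Gamma X^T+Y\big)^2\ :\ \Gamma\in M_N\otimes M_r\ ,\ -\one\leq\Gamma\leq\one\Big\}\ .
\end{equation}
Taking direct sums shows that $V(X\otimes\one_k,Y\otimes\one_k)=kV(X,Y)$.

\begin{thm}\label{GAUSSTHM}
There is a universal constant $C_0$ such that for every $n$, every admissible pair $(X,Y)$ and every $0<\e\leq\frac1{10}$, the operation $\Psi=P_\e\Psi_{X,Y}$ satisfies
$$
\frac{\e^2}4V(X,Y)\ \leq\ n\log2-\Ent^G_\infty(\Psi)\ \leq\ n\log2-\Ent_\infty(\Psi)\ \leq\ \frac{\e^2}4\Big(V(X,Y)+\frac{C_0N}{(\log\frac1\e)^{1/6}}\Big)\ .
$$
\end{thm}

For a fixed number of uses, an expansion of this kind is just Taylor's formula. The content of the theorem is that the limit $k\to\infty$ is taken first. In that limit the output need not be near $\tau$ in any norm, and the input covariance does not determine the leading term. For instance, the equal mixture of the vacuum and the anti-vacuum on many modes has covariance zero, but its output entropy under $P_\e$ is within $\log 2$ of that of the vacuum.

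Theorem~\ref{GAUSSTHM} leads to a negative answer to the second question, which is our main result. A matrix is called {\em rational} if its entries lie in ${\mathbb Q}+i{\mathbb Q}$.

\begin{thm}\label{MAINTHM}
{\it (1)} No algorithm, given a rational gauge invariant admissible pair $(X,Y)$, returns a number within $1$ of $\Ent_\infty(\Psi_{X,Y})$.

\smallskip
\noindent{\it (2)} No algorithm, given a Mehler operation $\Psi_{X,0}$ with $X$ rational and diagonal, a rational gauge invariant $H$ and a rational $E$, returns a number within $1$ of $C(\Psi_{X,0},H,E)$.
\end{thm}

Thus neither quantity is given by any formula that can be evaluated numerically, such as an optimization over a computable number of uses. The operations in part {\it (2)} are among the product channels of \cite{B05b}. Earlier hardness results for capacities, such as those of Bhattacharyya, Mehta and Zhao \cite{BMZ26}, concern general channels and other capacities.

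The phenomenon is not caused by the superselection rule or by the grading. One may regard $\Psi$ as an ordinary channel on all operators on $\scK$, form ordinary tensor products, and let $\Ent^{\rm ord}_{\min}$ denote the minimum output entropy over all inputs, even or not.

\begin{cl}\label{ORDCL}
No algorithm, given a pair as in part {\it (1)} of Theorem~\ref{MAINTHM}, returns a number within $1$ of $\lim_k\frac1k\Ent^{\rm ord}_{\min}(\Psi_{X,Y}^{\otimes k})$. Moreover, for every $K>0$ there is a gauge invariant Gaussian operation $\Psi$ with
$$
\Ent^{\rm ord}_{\min}(\Psi\otimes\Psi)<2\,\Ent^{\rm ord}_{\min}(\Psi)-K\ .
$$
\end{cl}

Additivity in this ordinary sense was disproved by Hastings \cite{Has09} with random channels. Constructive counterexamples and unbounded gaps have been found recently \cite{SG26,W26,CLW26}, with channels built for the purpose. Corollary~\ref{ORDCL} shows that free Fermions suffice.

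Theorem~\ref{GAUSSTHM} is proved in Section~\ref{GAUSSSEC}. From an arbitrary input we extract an operator valued covariance, namely a Hessian of the output density, and we round it to a matrix $\Gamma$ as in \eqref{VDEF}. Section~\ref{VARSEC} shows that $V$ is uncomputable, using the theorem ${\rm MIP}^*={\rm RE}$ of Ji, Natarajan, Vidick, Wright and Yuen \cite{JNVWY20}. Theorem~\ref{MAINTHM} and Corollary~\ref{ORDCL} are proved in Section~\ref{CAPSEC}, and an appendix supplies a lemma on permutation invariant states. We do not prove that Gaussian inputs are exactly optimal at finite noise, so Bravyi's conjecture is not settled here. Nor do we decide whether the capacity without an energy constraint is computable.

Finally, we compare with Bosons. There the Gaussian optimizer conjecture was proved for gauge covariant channels by Giovannetti, Holevo and Garc\'ia-Patr\'on \cite{GHG15}. Very recently Gao and Adesso \cite{GA26} reduced the energy constrained capacity of every Bosonic Gaussian channel to an optimization over the covariances of a single use. Their argument uses the geodesic convexity of the entropy on pure Gaussian states. Pure Gaussian states of Fermions form a compact manifold, on which the corresponding problem is a non-commutative relative of the maximum cut problem. By Theorem~\ref{MAINTHM}, the theorem of Gao and Adesso has no Fermionic counterpart.

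\section{Proof of the Gaussian optimizer theorem}\label{GAUSSSEC}

We prove the following bound, which includes a linear term needed for the capacity.

\begin{thm}\label{UPPERTHM}
Let $(X,Y)$ be admissible, let $\rho=\Psi_{X,Y}\rho_0$ for a density matrix $\rho_0$, and let $H$ be an Hermitian $N\times N$ matrix with $\|H\|\leq1$. Then for $0<\e\leq\frac1{10}$,
$$
\frac4{\e^2}D(P_\e\rho)+2\Tr(H\Gamma_\rho)+\Tr H^2\leq V(X,Y+H)+\frac{C_0N}{(\log\frac1\e)^{1/6}}\ .
$$
\end{thm}

Throughout this section $\rho_0$ and $\rho$ are fixed, and $C$ denotes a universal constant that may change from line to line. The noise is parameterized either by $\e\in(0,1)$ or by $t>0$, and we write
$$
\e=\frac1{t+1}\ ,\qquad \sigma=P_\e\rho\ ,\qquad \|T\|_\rho^2=\tau(\rho T^*T)\ ,\qquad\|T\|_\sigma^2=\tau(\sigma T^*T)\ .
$$
We use the following rules, which are checked on monomials. The $\partial_j$ anti-commute, $\theta_j$ is the adjoint of $\partial_j$, $\partial_j\theta_k+\theta_k\partial_j=\delta_{jk}$, and $\partial_jP_\e=\sqrt\e P_\e\partial_j$. If $T$ has parity $p\in\{0,1\}$, then
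\begin{equation}\label{RULES}
\begin{gathered}
\partial_jT=\tfrac12\big(c_jT-(-1)^pTc_j\big)\ ,\qquad (\partial_jT)^*=-(-1)^p\partial_j(T^*)\ ,\\
\partial_j(TT')=(\partial_jT)T'+(-1)^pT\partial_jT'\ .
\end{gathered}
\end{equation}

\subsection{A family of quadratic forms}

For $I\subseteq\{1,\dots,N\}$ let $\partial_I$ be the ordered product of the $\partial_j$, $j\in I$. Define
$$
n_d(T)=\sum_{|I|=d}\|\partial_IT\|_\rho^2\qquad{\rm and}\qquad q_T(t)=\sum_{d\geq0}t^dn_d(T)\ .
$$
The first lemma expresses all of the output norms through this one polynomial. Its second part is where the anti-commutation relations enter.

\begin{lm}\label{QLEM}
{\it (1)} For all $T$, $\|T\|_\sigma^2=q_{P_\e T}(t)$. In particular $\sigma$ is invertible.

\noindent{\it (2)} If $T$ is odd, then $q_{T^*}(t)=-q_T(-t-2)$ as polynomials in $t$.

\noindent{\it (3)} If $T$ is odd and $t\geq2$, then $n_0(T)+n_0(T^*)\leq\sum_{d\geq1}2^dn_d(T)\leq\frac2tq_T(t)$.
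\end{lm}

\begin{proof}
The product $(\partial_Ic_A)^*\partial_Ic_B$ equals $c_A^*c_B$ if $I\subseteq A\cap B$, and is zero otherwise. Hence for $T=\sum_AT_Ac_A$,
\begin{equation}\label{QFORM}
q_T(t)=\sum_{A,B}\overline{T_A}T_B\,(t+1)^{|A\cap B|}\,\tau(\rho c_A^*c_B)\ .
\end{equation}
Since $P_\e(c_A^*c_B)=\e^{(|A|+|B|)/2}\e^{-|A\cap B|}c_A^*c_B$, the identity in {\it (1)} follows. If $T\neq0$ has degree $d$, then some $\partial_IT$ with $|I|=d$ is a non-zero constant, so $q_T(t)>0$. Thus $\sigma$ is invertible.

The formula \eqref{QFORM} for $T^*$ is the same sum with $c_Bc_A^*$ in place of $c_A^*c_B$. When $|A|$ and $|B|$ are odd, $c_Bc_A^*=-(-1)^{|A\cap B|}c_A^*c_B$, which proves {\it (2)}. At $t=0$ this gives
$$
n_0(T)+n_0(T^*)=q_T(0)-q_T(-2)=-\sum_{d\geq1}(-2)^dn_d(T)\ ,
$$
and {\it (3)} follows.
\end{proof}

\subsection{A monotonicity formula}

For an $N$-tuple $F=(F_1,\dots,F_N)$ of odd operators, let $n_d(F)$ and $q_F$ denote the sums over the components. Put
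$$
\ell(F)=\sum_j\tau(F_j^*\partial_j\rho)\qquad{\rm and}\qquad h_F(t)=q_F'(t)-q'_F(0)=\sum_{d\geq2}d\,t^{d-1}n_d(F)\ .
$$
Define
\begin{equation}\label{JDEF}
J(t)=\max_F\big\{2\,{\rm Re}\,\ell(F)-q_F(t)\big\}\qquad{\rm and}\qquad U(t)=(t+2)J(t)\ .
\end{equation}
For $t>0$ the form $q_F(t)$ is positive definite, so $J$ is a rational function and the maximizer $F$ is unique. It satisfies $J(t)=q_F(t)$ and $J'(t)=-q'_F(t)$. Any other tuple $F'$ falls short of the maximum by $q_{F-F'}(t)$.

The function $J$ is a Fisher information. Define the logarithmic derivatives $L_j=(\partial_j\sigma)\sigma^{-1}$, and put $\cI(\e)=\sum_j\|L_j\|_\sigma^2$.

\begin{lm}\label{MONOLEM}
The maximizer in \eqref{JDEF} is $F_j=\e^{-1/2}P_\e L_j$, and $\cI(\e)=\e J(t)$. For $t\geq2$,
\begin{equation}\label{MONO}
J(t)\leq\frac Nt\ ,\qquad -U'(t)\geq\frac t2h_F(t)\geq0\ ,\qquad D(P_\e\rho)\leq\frac{\e^2}4U(t)\ .
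\end{equation}
In particular $0\leq U\leq2N$ on $[2,\infty)$.
\end{lm}

\begin{proof}
The expression $2\,{\rm Re}\,\tau(T^*\partial_j\sigma)-\|T\|_\sigma^2$ has its maximum $\|L_j\|_\sigma^2$ at $T=L_j$. Substitute $P_\e T=\sqrt\e F_j$, and use $\partial_j\sigma=\sqrt\e P_\e\partial_j\rho$ and Lemma~\ref{QLEM}. This gives the first two statements.

By \eqref{RULES} and the Cauchy-Schwarz inequality, $|\tau(F_j^*\partial_j\rho)|\leq\frac12(\|F_j\|_\rho+\|F_j^*\|_\rho)$. Part {\it (3)} of Lemma~\ref{QLEM} then gives $|\ell(F)|^2\leq\frac Ntq_F(t)$, so that $J\leq N/t$. Next, with $n_d=n_d(F)$,
$$
-U'(t)=(t+2)q_F'(t)-q_F(t)=\sum_{d\geq2}(d-1)t^dn_d+\Big(\sum_{d\geq1}2d\,t^{d-1}n_d-n_0\Big)\ .
$$
The last bracket is non-negative, again by part {\it (3)}. Since $d-1\geq d/2$, this proves the second inequality.

Finally, $\e\frac{\rm d}{{\rm d}\e}\sigma=\frac12\sum_j\theta_j\partial_j\sigma$, so that, as in \cite{Gr75,CM14},
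$$
\e\frac{\rm d}{{\rm d}\e}D(\sigma)=\frac12\sum_j\tau\big((\partial_j\sigma)^*\partial_j\log\sigma\big)\leq\frac12\cI(\e)\leq\frac{\e^2}2U(t)\ .
$$
For the first inequality here, write $\partial_j\sigma=\frac12[c_j,\sigma]$ and $\partial_j\log\sigma=\frac12[c_j,\log\sigma]$ in an eigenbasis of $\sigma$, and use $\frac{\log x-\log y}{x-y}\leq\frac12(\frac1x+\frac1y)$. Now integrate from $\e=0$, where $D$ vanishes, using the fact that $U$ is decreasing.
\end{proof}

\subsection{A matrix Li--Yau inequality}

We now work with matrices $T=(T_{jk})\in M_N\otimes\scA$ whose entries are even. We write $\sigma$ for $\one\otimes\sigma$, apply $P_\e$ entrywise, and put
$$
\langle T,T'\rangle=(\Tr\otimes\tau)(T^*T'\sigma)\ ,\qquad\|T\|_\sigma^2=\langle T,T\rangle=\sum_{j,k}\|T_{jk}\|_\sigma^2\ .
$$
Note that $\|T\|_\sigma\leq\sqrt N\|T\|$, where $\|T\|$ is the operator norm. The matrix that plays the role of a covariance is
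\begin{equation}\label{GDEF}
G_{jk}:=-\e^{-1}\partial_kL_j\ .
\end{equation}
For a Gaussian state it is $\Gamma_\rho+{\mathcal O}(\e)$. In general it satisfies a one-sided bound, analogous to the bound on the Hessian of the logarithm of a positive solution of the heat equation \cite{LY86,Ham93}.

\begin{lm}\label{LYLEM}
The matrix $G\sigma$ is Hermitian, and
\begin{equation}\label{LY}
G\sigma\leq\big(XX^T+Y+t^{-1}\one\big)\otimes\sigma\ .
\end{equation}
If $t\geq2$ and $H$ is as in Theorem~\ref{UPPERTHM}, then $|\langle H,G\rangle-\Tr(H\Gamma_\rho)|\leq N/t$.
\end{lm}

\begin{proof}
By \eqref{RULES}, $\e G\sigma=\cC$, where
$$
\cC_{jk}=\partial_j\partial_k\sigma-(\partial_j\sigma)\sigma^{-1}\partial_k\sigma=\partial_j\partial_k\sigma+(\partial_j\sigma)^*\sigma^{-1}\partial_k\sigma\ ,
$$
and $\cC$ is Hermitian. The scalar matrix $(\tau(\cC_{jk}))$ is the sum of $\Gamma_\sigma=\e\Gamma_\rho$ and a positive matrix of trace $\cI(\e)\leq\e N/t$. This proves the last statement.

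Let $\Phi=\Psi_{\sqrt\e X,\e Y}$, so that $\sigma=\Phi\rho_0$. Put $b_j=\sqrt\e\sum_lX_{jl}c_l$, $K=\e(XX^T+Y)$ and $M=\one-K$. Admissibility gives $-\e\one\leq K\leq\e\one$. From \eqref{PSIDEF},
$$
\sqrt\e\sum_lX_{jl}\Phi\theta_l=\e\sum_l(XX^T)_{jl}\theta_l\Phi\qquad{\rm and}\qquad\sqrt\e\sum_lX_{jl}\Phi\partial_l=\Big(\partial_j+\e\sum_lY_{jl}\theta_l\Big)\Phi\ .
$$
Adding these, we obtain for every $T\in\scA$
\begin{equation}\label{INTERTWINE}
\Phi(b_jT)=\sum_lM_{jl}\,\partial_l\Phi(T)+\sum_lK_{jl}\,c_l\Phi(T)\ .
\end{equation}

Put $b_0=\one$ and $\Sigma_{jk}=\Phi(b_j\rho_0b_k)$ for $0\leq j,k\leq N$. The block matrix $\Sigma$ is positive because $\Phi$ is completely positive, and $\Sigma_{00}=\sigma$. Take $T=\rho_0$ in \eqref{INTERTWINE} and pass to adjoints. This gives
$$
\Sigma_{0k}=-\sum_m(\partial_m\sigma)M_{mk}+\sum_m\sigma c_mK_{mk}\qquad(k\geq1)\ .
$$
Now apply \eqref{INTERTWINE} with $T=\rho_0b_k$ and with $T=\rho_0$. The terms containing $K_{jl}c_l$ cancel in the Schur complement, and for $j,k\geq1$,
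\begin{align*}
\Sigma_{jk}-\Sigma_{j0}\sigma^{-1}\Sigma_{0k}&=\sum_lM_{jl}\big(\partial_l\Sigma_{0k}-(\partial_l\sigma)\sigma^{-1}\Sigma_{0k}\big)\\
&=(MK)_{jk}\,\sigma-(M\cC M)_{jk}\ .
\end{align*}
The Schur complement is positive, so $\cC\leq KM^{-1}\otimes\sigma$. Since $KM^{-1}=K+K^2M^{-1}\leq K+\frac{\e^2}{1-\e}\one$, \eqref{LY} follows.
\end{proof}

\subsection{The choice of a scale}

Let $\e\leq\frac12$. Adjoin Majorana operators $c_j',c_j''$ to $\scA$, and let $\pi_\pm$ be the embeddings of $\scA$ into the larger algebra that are given by
$$
\pi_\pm(c_j)=\sqrt\e\,c_j+\sqrt{\tfrac12-\e}\;c'_j\pm\sqrt{\tfrac12}\,c_j''\ .
$$
Each $\pi_+(c_j)$ anti-commutes with each $\pi_-(c_k)$, so $\pi_+(T)$ and $\pi_-(T')$ commute when $T$ and $T'$ are even. The tracial conditional expectation of $\pi_\pm(T)$ onto $\scA$ is $P_\e T$. Thus in the state $\tau(\rho\,\cdot)$ we have two copies of the output $\sigma$, and
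\begin{equation}\label{FLDEF}
\fl(T)^2:=\|T\|_\sigma^2-\|P_\e T\|_\rho^2=\|\pi_\pm(T)-P_\e T\|_\rho^2\ .
\end{equation}
This {\em fluctuation} is a seminorm. It is bounded by $\|T\|_\sigma$ and vanishes on scalars. For a matrix we sum its square over the entries.

Since $U$ is bounded and monotone, there is a scale at which it is nearly constant, and at that scale $G$ hardly fluctuates. A pigeonhole argument plays a similar part in the de Finetti theorems of \cite{BH16}.

\begin{lm}\label{SCALELEM}
Let $t_0\geq9$ and $\eta=(\log t_0)^{-1/2}$. There is a $t\in[\sqrt{t_0},t_0]$ at which
$$
U(t)\leq\|G\|_\sigma^2+4\eta^2N\qquad{\rm and}\qquad\fl(G)\leq C\eta\sqrt N\ ,
$$
and at which there is an Hermitian $G^a\in M_N\otimes\scA$ with even entries such that $G^a_{jk}=-G^a_{kj}$ and $\|G-G^a\|_\sigma\leq C\eta\sqrt N$.
\end{lm}

\begin{proof}
By Lemma~\ref{MONOLEM}, the function
$$
f(t)=-tU'(t)-tU'(t+2)+\big(U(t)-U(t+2)\big)
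$$
is a sum of three non-negative terms, and $\int_{\sqrt{t_0}}^{t_0}f(t)\,{\rm d}t/t\leq6N$. Fix $t$ in this interval with $f(t)\leq12\eta^2N$. Note that $t\geq3$ and $1/t\leq\eta^2$. Let $F$ and $F^+$ be the maximizers in \eqref{JDEF} at $t$ and at $t+2$. By \eqref{MONO},
\begin{equation}\label{SMALLH}
(t+1)^2\big(h_F(t)+h_{F^+}(t+2)\big)\leq C\eta^2N\ .
\end{equation}

For any odd tuple $F'$, define $G[F']_{jk}=-(t+1)P_\e^{-1}\partial_kF'_j$, so that $G=G[F]$. Since $\sum_{j,k}n_d(\partial_kF'_j)=(d+1)n_{d+1}(F')$, Lemma~\ref{QLEM} gives
\begin{equation}\label{GNORM}
\|G[F']\|_\sigma^2=(t+1)^2\big(n_1(F')+h_{F'}(t)\big)\ ,\qquad\fl(G[F'])^2=(t+1)^2h_{F'}(t)\ .
\end{equation}
The bound on $\fl(G)$ follows. Also $J(t)\leq tq_F'(t)+n_0(F)\leq tq_F'(t)+\frac2tJ(t)$, and hence
$$
U(t)\leq(t+1)^2q_F'(t)+\tfrac2tU(t)\leq\|G\|_\sigma^2+4\eta^2N\ .
$$

We next replace $F$ by a tuple of skew-adjoint operators. Let $F^-_j=-(F_j^+)^*$. Then $\ell(F^-)=\overline{\ell(F^+)}$ by \eqref{RULES}. By part {\it (2)} of Lemma~\ref{QLEM},
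\begin{align*}
q_{F^-}(t)&=-q_{F^+}(-t-2)\leq q_{F^+}(t+2)\ ,\\
h_{F^-}(t)&=q'_{F^+}(-t-2)-q'_{F^+}(-2)\leq h_{F^+}(t+2)\ .
\end{align*}
The same two bounds hold trivially with $F^+$ on the left. By convexity they hold for $F'=\frac12(F^++F^-)$. Thus $F'$ attains at least the value $J(t+2)$ in the problem \eqref{JDEF} at $t$, and
$$
t\,n_1(F-F')\leq q_{F-F'}(t)\leq J(t)-J(t+2)=\frac{U(t)-U(t+2)+2J(t+2)}{t+2}\leq\frac{C\eta^2N}{t}\ .
$$
Together with \eqref{SMALLH} and \eqref{GNORM}, this shows that $G'=G[F']$ satisfies $\|G-G'\|_\sigma\leq C\eta\sqrt N$.

Each $F'_j$ is skew-adjoint, and so by \eqref{RULES} is each entry of $G'$. Write $G'=G^a+G^s$, with $G^a$ antisymmetric and $G^s$ symmetric in the indices $j,k$. Then $G^a$ is Hermitian, $G^s$ is skew-Hermitian, and $\langle G^s,G^a\rangle=0$. Since $G\sigma$ is Hermitian, $\langle G^s,G\rangle$ is purely imaginary. Therefore $\|G^s\|_\sigma^2={\rm Re}\langle G^s,G'-G\rangle$. This gives $\|G^s\|_\sigma\leq\|G'-G\|_\sigma$, and so $\|G-G^a\|_\sigma\leq2\|G-G'\|_\sigma$.
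\end{proof}

\subsection{Rounding to a Gaussian covariance}

The inequality \eqref{LY} bounds $G$ from above. For a scalar matrix, antisymmetry would then give a bound from below, but transposition does not preserve the order in $M_N\otimes\scA$. The second copy of the output overcomes this difficulty.

\begin{lm}\label{CONTRLEM}
At the scale $t$ of Lemma~\ref{SCALELEM} there is an Hermitian contraction $\widetilde\Gamma\in M_N\otimes\scA$ such that
$$
\big\|G-(X\widetilde\Gamma X^T+Y)\big\|_\sigma\leq C\eta^{1/3}\sqrt N\ .
$$
\end{lm}

\begin{proof}
Let $\kappa=\eta^{2/3}$, so that $1/t\leq\kappa\leq1$. Put $X_\kappa=(XX^T+\kappa\one)^{1/2}$, which is real and symmetric, and define
$$
\Gamma=X_\kappa^{-1}(G^a-Y)X_\kappa^{-1}\qquad{\rm and}\qquad\Gamma'=X_\kappa^{-1}(G-Y)X_\kappa^{-1}\ .
$$
The matrix $\Gamma$ is Hermitian and antisymmetric, and $\Gamma'\sigma\leq\sigma$ by \eqref{LY}. By Lemma~\ref{SCALELEM}, both $\|\Gamma-\Gamma'\|_\sigma$ and $\fl(\Gamma)$ are at most $\delta:=C\eta\sqrt N/\kappa$. For the positive part $T=(\Gamma-\one)_+$,
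$$
\|T\|_\sigma^2=\langle T,\Gamma-\Gamma'\rangle+(\Tr\otimes\tau)\big(T(\Gamma'\sigma-\sigma)\big)\leq\delta\|T\|_\sigma\ .
$$
Hence $\|(\Gamma-\one)_+\|_\sigma\leq\delta$.

Let $\xi$ be the GNS vector of the state $\tau(\rho\,\cdot)$ on the enlarged algebra, and put $\Omega=\sum_je_j\otimes e_j\otimes\xi$. Let $\Gamma_+$ be $\pi_+(\Gamma)$ acting with its matrix indices on the first factor $\C^N$, and let $\Gamma_-$ be $\pi_-(\Gamma)$ acting with its matrix indices on the second. These are commuting Hermitian operators, and $\|\varphi(\Gamma_\pm)\Omega\|=\|\varphi(\Gamma)\|_\sigma$ for every function $\varphi$. By antisymmetry and \eqref{FLDEF},
$$
\|(\Gamma_++\Gamma_-)\Omega\|^2=\sum_{j,k}\|\pi_+(\Gamma_{jk})-\pi_-(\Gamma_{jk})\|_\rho^2\leq4\delta^2\ .
$$
Apply the inequality $(-x-1)_+\leq(y-1)_++|x+y|$ to the joint spectral measure of $\Gamma_+$ and $\Gamma_-$ in $\Omega$. It gives $\|(-\Gamma-\one)_+\|_\sigma\leq3\delta$.

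Let $\Gamma^\flat$ be obtained by truncating the spectrum of $\Gamma$ to $[-1,1]$. Then $\|\Gamma-\Gamma^\flat\|_\sigma\leq4\delta$. Write $X=X_0O$ with $O$ orthogonal, and put $\widetilde\Gamma=O^T\Gamma^\flat O$. Since $\|X_\kappa\|\leq\sqrt2$ and $\|X_\kappa-X_0\|\leq\sqrt\kappa$,
$$
\big\|G^a-(X\widetilde\Gamma X^T+Y)\big\|_\sigma\leq8\delta+3\sqrt{\kappa N}\leq C\eta^{1/3}\sqrt N\ .\qedhere
$$
\end{proof}

It remains to replace the state $\sigma$ by a trace. For this we use the level sets of $\sigma$, a device due to Connes \cite{Co76}; see also \cite{V22}.

\begin{proof}[Proof of Theorem~\ref{UPPERTHM}]
Let $\e_0\leq\frac1{10}$ be the noise level in the theorem. Put $t_0=\e_0^{-1}-1$, and work at the scale $t\leq t_0$ of Lemma~\ref{SCALELEM}. Let $T=X\widetilde\Gamma X^T+Y+H$. Then $T$ is Hermitian, $\|T\|_\sigma\leq2\sqrt N$, and $\|T-(G+H)\|_\sigma\leq\delta:=C\eta^{1/3}\sqrt N$.

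Choose a basis of $\scK$ in which $2^{-n}\sigma={\rm diag}(\lambda_a)$, so that $\sum_a\lambda_a=1$. Let $T_{ab}$ and $B_{ab}$ be the $N\times N$ blocks of $T$ and of $2^{-n}(G+H)\sigma$, and let $|\cdot|$ be the Hilbert-Schmidt norm. Then
$$
\sum_{a,b}\lambda_b^{-1}|\lambda_bT_{ab}-B_{ab}|^2\leq\delta^2\ .
$$
Both block matrices are Hermitian, so the same bound holds with $\lambda_a$ in place of $\lambda_b$. By the Cauchy-Schwarz inequality, used twice,
$$
\sum_{a,b}\frac{(\lambda_a-\lambda_b)^2}{\lambda_a+\lambda_b}|T_{ab}|^2\leq2\delta^2\qquad{\rm and\ hence}\qquad\sum_{a,b}|\lambda_a-\lambda_b|\,|T_{ab}|^2\leq2\delta\|T\|_\sigma\ .
$$
Let $p_y$ be the projection onto the span of the basis vectors with $\lambda_a>y$. The compression $p_yTp_y$ has the form appearing in the definition of $V(X,Y+H)$, with $r={\rm rank}\,p_y$. Since $\int_0^\infty{\rm rank}\,p_y\,{\rm d}y=1$,
$$
\sum_{a,b}\min(\lambda_a,\lambda_b)|T_{ab}|^2=\int_0^\infty\Tr(p_yTp_y)^2\,{\rm d}y\leq V(X,Y+H)\ .
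$$
Therefore $\|T\|_\sigma^2=\sum_{a,b}\frac12(\lambda_a+\lambda_b)|T_{ab}|^2\leq V(X,Y+H)+\delta\|T\|_\sigma$, and
$$
\|G\|_\sigma^2+2\langle H,G\rangle+\Tr H^2=\|G+H\|_\sigma^2\leq V(X,Y+H)+C\eta^{1/3}N\ .
$$
By Lemmas~\ref{MONOLEM} and \ref{SCALELEM},
$$
4\e_0^{-2}D(P_{\e_0}\rho)\leq U(t_0)\leq U(t)\leq\|G\|_\sigma^2+4\eta^2N\ .
$$
By Lemma~\ref{LYLEM}, $\langle H,G\rangle$ differs from $\Tr(H\Gamma_\rho)$ by at most $\eta^2N$. Since $\log t_0\geq\frac12\log\frac1{\e_0}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{GAUSSTHM}]
The last inequality is Theorem~\ref{UPPERTHM} with $H=0$, applied to $k$ uses and divided by $k$. The middle one is trivial.

For the first, let $\Gamma$ be as in \eqref{VDEF}. The matrix
\begin{equation}\label{REALIFY}
\tfrac12(\Gamma-\overline\Gamma)\otimes\one_2+\tfrac12(\Gamma+\overline\Gamma)\otimes s
\end{equation}
is purely imaginary. Diagonalizing $s$ in the last factor turns it into $\Gamma\oplus(-\overline\Gamma)$. It is therefore the covariance of a Gaussian state on $2r$ uses. Since $\overline X=X$ and $\overline Y=-Y$, it gives the same value in \eqref{VDEF} as $\Gamma$ does. Apply \eqref{PINSKER} to the output of products of this state.
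\end{proof}

\section{The Gaussian variational problem}\label{VARSEC}

In this section we prove the following theorem.

\begin{thm}\label{VTHM}
No algorithm, given a rational $\beta>0$ and a rational gauge invariant admissible pair $(X,Y)$ with $X$ positive and diagonal, returns a number within $\beta$ of $V(X,Y)$.
\end{thm}

Here $\tr$ denotes the normalized trace on a matrix algebra, and $\|\cdot\|_1$ and $\|\cdot\|_2$ are the associated norms. We use ${\rm MIP}^*={\rm RE}$ in the following form.

\begin{thm}[Ji, Natarajan, Vidick, Wright and Yuen \cite{JNVWY20}]\label{MIPTHM}
There is an algorithm that assigns to each Turing machine a finite two-player game with these properties. If the machine halts, the game is won with probability one by projective measurements on a finite dimensional maximally entangled state. If it does not halt, no finite dimensional quantum strategy wins with probability greater than $\frac12$.
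\end{thm}

In \cite{JNVWY20} the perfect strategy is projective and consistent. Its measurements therefore commute with the reduced state, and restricting to an eigenspace of that state gives the form above.

\subsection{From a graph to a Gaussian operation}

A {\em labeled graph} is a finite simple graph with an integer $h_v$ at each vertex. Each edge $e=(v,w)$ has an orientation, a positive integer $a_e$, and a matrix $u_e\in\{i\one_2,s\}$. For Hermitian contractions $g_v\in M_2\otimes M_r$, put
$$
\cW(g)=\sum_{e=(v,w)}a_e^2\tr(g_vu_eg_wu_e^*)+\sum_vh_v\tr(sg_v)\ ,
$$
and let $\cW_*$ be the infimum over $r$ and $g$. Since $\cW$ is affine in each $g_v$, the infimum may be taken over $g$ with $g_v^2=\one$.

Given a labeled graph on $n$ vertices, choose distinct rationals $x_v\in[\frac12,\frac34]$, and put $\mu_{vw}=|x_v^2-x_w^2|$. Let $X={\rm diag}(x_v)\otimes\one_2$. For rational $\delta>0$, define an Hermitian matrix $Y$ by prescribing the $2\times2$ blocks
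$$
(XYX)_{vw}=\delta a_e\mu_{vw}u_e\quad{\rm for}\ e=(v,w)\ ,\qquad(XYX)_{vv}=-\delta^2h_vs\ ,
$$
with zero blocks for non-adjacent vertices. The pair $(X,Y)$ is rational and gauge invariant, and it is admissible for small $\delta$.

\begin{lm}\label{PERTLEM}
As $\delta\to0$,
$$
V(X,Y)=\Tr X^4+\Tr Y^2+4\delta^2\Big(\sum_ea_e^2-\cW_*\Big)+{\mathcal O}(\delta^3)\ ,
$$
with an implied constant that can be computed from the graph and the $x_v$.
\end{lm}

\begin{proof}
All implied constants below are explicit and independent of $r$. By convexity we may assume $\Gamma^2=\one$ in \eqref{VDEF}. Write $\Gamma$ in blocks $\Gamma_{vw}\in M_2\otimes M_r$, and put $g_v=\Gamma_{vv}$. Then $\frac1r\Tr(X\Gamma X+Y)^2=\Tr X^4+\Tr Y^2+2\Delta(\Gamma)$, where
$$
\Delta(\Gamma)=-\sum_{v<w}\mu_{vw}^2\|\Gamma_{vw}\|_2^2+4\delta\sum_{e=(v,w)}a_e\mu_{vw}\,{\rm Re}\tr(u_e^*\Gamma_{vw})-2\delta^2\sum_vh_v\tr(sg_v)\ .
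$$
For $e=(v,w)$ put $\hat u_e=\frac12(u_e-g_vu_eg_w)$. Then
\begin{equation}\label{UHAT}
\|\hat u_e\|_2^2\leq\tfrac12\big(1-\tr(g_vu_eg_wu_e^*)\big)=\tr(u_e^*\hat u_e)\ ,
\end{equation}
with equality if $g_v^2=g_w^2=\one$.

We first bound $\Delta$ from above. Since $\Delta(\one)=0$, we may assume $\Delta(\Gamma)\geq0$, and this forces $\|\Gamma_{vw}\|_2={\mathcal O}(\delta)$ for $v\neq w$. By $\Gamma^2=\one$, both $\one-g_v^2$ and $g_v\Gamma_{vw}+\Gamma_{vw}g_w$ are sums of products of two off-diagonal blocks. They are therefore ${\mathcal O}(\delta^2)$ in $\|\cdot\|_1$, and so is
$$
\Gamma_{vw}+g_v\Gamma_{vw}g_w=(\one-g_v^2)\Gamma_{vw}+g_v(g_v\Gamma_{vw}+\Gamma_{vw}g_w)\ .
$$
Hence $\tr(u_e^*\Gamma_{vw})=\tr(\hat u_e^*\Gamma_{vw})+{\mathcal O}(\delta^2)$. Completing the square, the edge $e$ contributes at most $4\delta^2a_e^2\|\hat u_e\|_2^2+{\mathcal O}(\delta^3)$ to $\Delta$. By \eqref{UHAT},
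\begin{equation}\label{DELTABD}
\Delta(\Gamma)\leq2\delta^2\Big(\sum_ea_e^2-\cW(g)\Big)+{\mathcal O}(\delta^3)\ .
\end{equation}

Conversely, let $g_v^2=\one$ for all $v$. Let $B$ be the Hermitian block matrix with $B_{vw}=2\delta a_e\hat u_e/\mu_{vw}$ for $e=(v,w)$, and with zero blocks on the diagonal and for non-adjacent vertices. It anti-commutes with ${\rm diag}(g_v)$. Therefore $\Gamma=({\rm diag}(g_v)+B)(\one+B^2)^{-1/2}$ is an Hermitian unitary, and it differs from ${\rm diag}(g_v)+B$ by ${\mathcal O}(\delta^2)$ in operator norm. For this $\Gamma$, \eqref{DELTABD} holds with equality.
\end{proof}

\subsection{From a game to a graph}

The first step is the encoding of a game as an independent set problem, as in \cite{MSSV25}. Regard the questions of the two players as disjoint, and let $q$ be their total number. Let ${\mathsf V}$ be the set of pairs $(x,a)$ consisting of a question and an answer. Join two such pairs if they are different answers to the same question. Join them also if they form a {\em losing pair}, meaning that the two questions can be asked together and the two answers lose. Call the edge set ${\mathsf E}$; we may assume it is non-empty. For $0\leq p_v\leq\one$ in a matrix algebra, put
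$$
\cF(p)=q-\sum_{v\in{\mathsf V}}\tr p_v+2\sum_{\{v,w\}\in{\mathsf E}}\tr(p_vp_w)\ ,
$$
and let $\cF_*$ be the infimum over all dimensions.

\begin{lm}\label{GAMELEM}
For the games of Theorem~\ref{MIPTHM}, $\cF_*=0$ if the machine halts, and $\cF_*\geq(10|{\mathsf E}|)^{-2}$ if it does not.
\end{lm}

\begin{proof}
Since $\cF$ is affine in each $p_v$, we may assume that the $p_v$ are projections. Then, with $T_x=\sum_ap_{x,a}$,
$$
\cF(p)=\sum_x\|\one-T_x\|_2^2+2\sum_{\{v,w\}\ {\rm losing}}\tr(p_vp_w)\geq0\ .
$$
A perfect strategy, with the second player's projections transposed, makes this zero.

Now suppose $\cF(p)\leq1$. Put $\hat T_x=\max(T_x,\one)$ and $\tilde p_{x,a}=\hat T_x^{-1/2}p_{x,a}\hat T_x^{-1/2}$, and add $(\one-T_x)_+$ to one of the $\tilde p_{x,a}$. This gives a POVM for each question. Since $1-y^{-1/2}\leq\frac12(y-1)$ for $y\geq1$, we have $\|\tilde p_v-p_v\|_2\leq2\sqrt{\cF(p)}$. On a maximally entangled state, with the second player's operators transposed, these POVMs lose with probability at most
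$$
\sum_{\{v,w\}\ {\rm losing}}\tr(\tilde p_v\tilde p_w)\leq\tfrac12\cF(p)+4|{\mathsf E}|\sqrt{\cF(p)}\leq5|{\mathsf E}|\sqrt{\cF(p)}\ .
$$
If the machine does not halt, this is at least $\frac12$.
\end{proof}

We would like to substitute $p_v=\frac12(\one+sg_v)$, which requires $g_v$ to commute with $s$. This is not automatic, because inputs need not be gauge invariant. We enforce it by attaching a twisted cycle to each vertex.

Give each edge of ${\mathsf E}$ the labels $a_e=1$ and $u_e=i\one_2$. For $v\in{\mathsf V}$ put $h_v=\deg(v)-1$, where the degree is taken in ${\mathsf E}$. Attach to $v$ a cycle $(v,v'),(v',v''),(v'',v'''),(v''',v)$ through three new vertices at which $h=0$. These four edges have $a_e=a:=|{\mathsf V}|$. The first three have $u_e=i\one_2$, and the last has $u_e=s$.

\begin{lm}\label{CYCLELEM}
For this labeled graph, $\cW_*=2\cF_*+\cW_0$, where $\cW_0=|{\mathsf V}|-|{\mathsf E}|-2q-4a^2|{\mathsf V}|$.
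\end{lm}

\begin{proof}
For $v\in{\mathsf V}$ put $d_v=\frac12(g_v+sg_vs)$, $o_v=\frac12(g_v-sg_vs)$ and $p_v=\frac12(\one+sd_v)$. Then $0\leq p_v\leq\one$. Expanding $\cF(p)$, and using $\tr(g_vg_w)=\tr(d_vd_w)+\tr(o_vo_w)$, we see that the original vertices and edges contribute
\begin{equation}\label{MAINPART}
2\cF(p)+|{\mathsf V}|-|{\mathsf E}|-2q+\sum_{\{v,w\}\in{\mathsf E}}\tr(o_vo_w)
\end{equation}
to $\cW(g)$. The last sum is at least $-\frac12\sum_v\deg(v)\|o_v\|_2^2$.

For Hermitian contractions, $\tr(gg')\geq\frac12\|g+g'\|_2^2-1$. Moreover
$$
2o_v=(g_v+g_{v'})-(g_{v'}+g_{v''})+(g_{v''}+g_{v'''})-(g_{v'''}+sg_vs)\ .
$$
Hence the cycle at $v$ contributes at least $a^2(\frac12\|o_v\|_2^2-4)$. Since $a^2\geq\deg(v)$, we obtain $\cW(g)\geq2\cF(p)+\cW_0$.

Conversely, given projections $p_v\in M_r$, take $g_v=s\otimes(2p_v-\one)$ and $g_{v''}=-g_{v'}=-g_{v'''}=g_v$. Then $o_v=0$, each cycle contributes $-4a^2$, and \eqref{MAINPART} gives $\cW(g)=2\cF(p)+\cW_0$.
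\end{proof}

\begin{proof}[Proof of Theorem~\ref{VTHM}]
Given a Turing machine, construct the game, the labeled graph and the pair $(X,Y)$. By Lemmas~\ref{PERTLEM} and \ref{CYCLELEM}, $V(X,Y)$ equals a known rational number, minus $8\delta^2\cF_*$, plus an error ${\mathcal O}(\delta^3)$ with a known constant. Choose $\delta$ so that the pair is admissible and the error is less than $\delta^2(10|{\mathsf E}|)^{-2}$. By Lemma~\ref{GAMELEM}, knowing $V(X,Y)$ to this same accuracy would decide whether the machine halts.
\end{proof}

\section{Entropy and capacity}\label{CAPSEC}

For every $m$ we have
$$
\Ent_\infty(\Psi^{(m)})=m\,\Ent_\infty(\Psi)\qquad{\rm and}\qquad C(\Psi^{(m)},H,mE)=m\,C(\Psi,H,E)\ .
$$
An algorithm for either quantity with any fixed error would therefore give one with arbitrarily small error. We show that the latter would contradict Theorem~\ref{VTHM}. Throughout, $(X,Y)$ and $\beta$ are as in that theorem, and $\sqrt\e$ is rational.

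\begin{proof}[Proof of Theorem~\ref{MAINTHM}, part (1)]
Choose $\e\leq\frac1{10}$ so that $C_0N(\log\frac1\e)^{-1/6}\leq\beta/2$, and compute $\Ent_\infty(\Psi_{\sqrt\e X,\e Y})$ to within $\e^2\beta/16$. By Theorem~\ref{GAUSSTHM}, this determines $V(X,Y)$ to within $\beta$.
\end{proof}

For the capacity we use the Mehler operation $\Psi=\Psi_{\sqrt\e X,0}$, and move $Y$ into the energy. If $\Gamma$ is a covariance on $k$ uses, let $\Gamma^{\rm av}$ be the average of its $k$ diagonal $N\times N$ blocks. Let $B$ be a rational gauge invariant covariance on one use, and consider the constraint
\begin{equation}\label{CONSTRAINT}
\Tr\big[(Y+XBX)\,X(\Gamma_{\bar\rho}^{\rm av}-B)X\big]\geq-\beta\ .
\end{equation}
This is an energy constraint with the rational gauge invariant matrix $H=-X(Y+XBX)X$, and products of the Gaussian state with covariance $B$ satisfy it. Let $C_B$ be the corresponding capacity, and define
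$$
c_B=\frac4{\e^2}C_B+\Tr(Y+XBX)^2\ .
$$
Let ${\mathcal B}$ be a finite set of such $B$ that comes within $\beta/4N$, in operator norm, of every gauge invariant covariance. Such a set can be computed.

\begin{lm}\label{CAPLEM}
There is a computable constant $C_N$, depending only on $N$, such that for $\e\leq\frac1{10}$,
$$
V(X,Y)-2\beta-C_N\e\ \leq\ \max_{B\in{\mathcal B}}c_B\ \leq\ V(X,Y)+2\beta+\frac{C_0N}{(\log\frac1\e)^{1/6}}\ .
$$
\end{lm}

\begin{proof}
Consider an ensemble on $k$ uses that satisfies \eqref{CONSTRAINT}. Put $A=X\Gamma^{\rm av}_{\bar\rho}X$ and $A_0=XBX$. Apply Theorem~\ref{UPPERTHM} to each $\rho_x$, with the pair $(X,0)$ and with $H=Y$. Averaging gives
$$
\frac4{k\e^2}\sum_xp_xD(\Psi^{(k)}\rho_x)\leq V(X,Y)-2\Tr(YA)-\Tr Y^2+\frac{C_0N}{(\log\frac1\e)^{1/6}}\ .
$$
By \eqref{PINSKER} and convexity,
$$
\frac4{k\e^2}D(\Psi^{(k)}\bar\rho)\geq\Tr A^2\geq2\Tr(A_0A)-\Tr A_0^2\ .
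$$
Subtract the second inequality from the first, and use \eqref{CONSTRAINT} in the form $\Tr[(Y+A_0)A]\geq\Tr[(Y+A_0)A_0]-\beta$. This gives the upper bound.

For the lower bound, use \eqref{REALIFY} to choose a Gaussian state $\omega$ on $r$ uses whose covariance $\Gamma$ satisfies $\frac1r\Tr(X\Gamma X+Y)^2\geq V(X,Y)-\beta$. Replacing $\Gamma$ by $\Gamma\oplus s\Gamma s$, we may assume that $\Gamma^{\rm av}$ is gauge invariant. Choose $B\in{\mathcal B}$ within $\beta/4N$ of $\Gamma^{\rm av}$, and put $A=X\Gamma^{\rm av}X$.

On $k=mr$ uses, form an ensemble by applying to the product of $m$ copies of $\omega$ a random permutation of the uses and an independent random sign change $c\mapsto\pm c$ on each use. These automorphisms commute with $\Psi^{(k)}$ and preserve $\Gamma^{\rm av}$. Hence the ensemble satisfies \eqref{CONSTRAINT}, and by \eqref{PINSKER} each of its outputs has $D\geq\frac{m\e^2}4\Tr(X\Gamma X)^2$.

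The average output is even on each use separately, so it is a permutation invariant state on the ordinary tensor product $\scK^{\otimes k}$. Let $\omega_1$ be the average of the $r$ one-use marginals of $\omega$. As $m\to\infty$, the two-use marginals of the average output converge to $\Psi\omega_1\otimes\Psi\omega_1$. By Lemma~\ref{SYMLEM}, its entropy is at least $k\,\Ent(\Psi\omega_1)-o(k)$.

Now $\Psi\omega_1=\one-\frac\e2\sum_{j,l}A_{jl}c_jc_l+{\mathcal O}(\e^2)$, with a constant depending only on $N$. Taylor's formula gives $\frac4{\e^2}D(\Psi\omega_1)\leq\Tr A^2+C_N\e$. Therefore
$$
\frac4{\e^2}C_B+C_N\e\geq\frac1r\Tr(X\Gamma X)^2-\Tr A^2=\frac1r\Tr(X\Gamma X+Y)^2-\Tr(A+Y)^2\ .
$$
Since $\Tr(A+Y)^2$ is within $\beta$ of $\Tr(XBX+Y)^2$, the lower bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MAINTHM}, part (2)]
Choose $\e$ so small that both $\e$-dependent errors in Lemma~\ref{CAPLEM} are at most $\beta$. Compute each of the finitely many $C_B$ to within $\e^2\beta/4$. This determines $V(X,Y)$ to within $4\beta$, and $\beta$ is arbitrary.
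\end{proof}

\begin{proof}[Proof of Corollary~\ref{ORDCL}]
The operators that are even on each of the $k$ uses form the same algebra in the graded and in the ordinary tensor product, and $\Psi^{(k)}$ and $\Psi^{\otimes k}$ agree on it. The conditional expectation onto this algebra is an average of $2^k$ unitary conjugations, and it commutes with both maps. It raises the entropy by an amount between $0$ and $k\log2$. Hence
\begin{equation}\label{ORDCOMP}
\big|\Ent^{\rm ord}_{\min}(\Psi^{\otimes k})-\Ent_{\min}(\Psi^{(k)})\big|\leq k\log2\ .
\end{equation}
The ordinary regularization is thus within $\log2$ of $\Ent_\infty$, which proves the first statement.

Suppose the second statement fails for some $K$. By \eqref{ORDCOMP}, every gauge invariant Gaussian operation then satisfies $\Ent_{\min}(\Psi^{(2)})\geq2\Ent_{\min}(\Psi)-K'$, where $K'=K+4\log2$. Apply this to $\Psi,\Psi^{(2)},\Psi^{(4)},\dots$ to obtain
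$$
\Ent_{\min}(\Psi)-K'\leq\Ent_\infty(\Psi)\leq\Ent_{\min}(\Psi)\ .
$$
But $\Ent_{\min}(\Psi)$ can be computed by a search over a finite net of inputs. So $\Ent_\infty$ could be computed with a fixed error, contrary to Theorem~\ref{MAINTHM}.
\end{proof}

\begin{remark}
For small $\e$, the operations used in part {\it (1)} are time-one maps of the semigroups classified in \cite[Section 4]{C26}. In the notation used there, $S=e^G$ with $G$ diagonal and $-G\geq\frac12\log\frac1\e$, while $R=\frac12(\one-S^2)+{\mathcal O}(\e)$. The solution of $R=\int_0^1e^{tG}Ae^{tG}{\rm d}t$ is $A=-G+{\mathcal O}(\e\log\frac1\e)$, and it satisfies the required condition $0\leq A\leq-2G$.
\end{remark}

\appendix

\section{The entropy of permutation invariant states}

The following lemma is a variant of the spectrum estimation theorem of Keyl and Werner \cite{KW01}. In this appendix density matrices have ordinary trace one.

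\begin{lm}\label{SYMLEM}
Let $\omega_k$ be permutation invariant density matrices on $(\C^d)^{\otimes k}$ whose two-site marginals converge to $\omega\otimes\omega$ along a sequence $k\to\infty$. Then $\Ent(\omega_k)\geq k\,\Ent(\omega)-o(k)$.
\end{lm}

\begin{proof}
Under Schur-Weyl duality, $\omega_k$ defines a random Young diagram $\lambda$ with at most $d$ rows. Put $x=\lambda/k$, and let $p$ be the vector of eigenvalues of $\omega$ in decreasing order.

The sum of all transpositions acts on the $\lambda$-component as the scalar $\frac12\sum_i\lambda_i^2+{\mathcal O}(k)$. Taking its expectation gives ${\mathbb E}|x|^2\to\Tr\omega^2=|p|^2$. Next consider the average over the $k$ sites of the one-site operator $\omega$. Its expectation tends to $|p|^2$, and on the $\lambda$-component it is bounded by its value $x\cdot p$ on a highest weight vector. Hence $\liminf{\mathbb E}\,x\cdot p\geq|p|^2$, and so ${\mathbb E}|x-p|^2\to0$.

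By permutation invariance, $\omega_k$ is maximally mixed on the irreducible representation of the symmetric group in each component. The logarithm of the dimension of that representation is $-k\sum_ix_i\log x_i+{\mathcal O}(\log k)$. The expectation of this logarithm is a lower bound for $\Ent(\omega_k)$, and the lemma follows.
\end{proof}

\end{document}
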